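# A proof of Dubrovin's universality conjecture for scalar Hamiltonian PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubrovin conjectured that, near a generic gradient catastrophe, solutions of Hamiltonian perturbations of $u_t+a(u)u_x=0$ are described by one special solution of the Painlevé equation $P_I^2$. This was known for the KdV hierarchy with analytic one-hump data. We prove it, with the conjectured error $O(\epsilon^{4/7})$, for every scalar Hamiltonian perturbation with nondegenerate top-order dispersion and for smooth data on the line or the circle. The proof also covers the Camassa–Holm, Whitham and other nonlocal equations. We also prove the uniqueness part of the conjecture: $P_I^2$ has exactly one real solution without real poles.

## 1. Introduction

The equation $P_I^2$ is
$$X=TU-\Big[\tfrac16U^3+\tfrac1{24}\big(U_X^2+2UU_{XX}\big)+\tfrac1{240}U_{XXXX}\Big].\tag{1}$$
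For $T\le |X|^{2/3}$, let $V(X,T)$ be the unique real root of $X=TV-V^3/6$. We use two published facts.

* **(U1)** (Claeys–Vanlessen [CV].) Equation (1) has a real solution $U\in C^\infty(\mathbb R^2)$ such that $U_T+UU_X+\frac1{12}U_{XXX}=0$ and $U(X,0)\sim-(6X)^{1/3}$ as $X\to\pm\infty$.
* **(U2)** (Claeys [Cl, Theorem 1.1].) $\sup_X|U(X,T)-V(X,T)|\to0$ as $T\to-\infty$.

### Setting and results

Let $\Omega$ be the line or a circle. Let $\mathcal S$ be the Schwartz space on the line, or $C^\infty$ on the circle. For a smooth real function $h(p_0,\dots,p_m)$, $m\ge1$, consider
$$u_t+\partial_x\Phi[u]=0,\qquad \Phi[u]=\sum_{j=0}^m(-\epsilon\partial_x)^j\,h_{p_j}(u,\epsilon u_x,\dots,\epsilon^m\partial_x^mu).\tag{2}$$
Thus $\Phi$ is the variational derivative of $\int h\,dx$. It is a smooth function of the variables $p_j=(\epsilon\partial_x)^ju$, $j\le 2m$. Put
$$f(u)=\Phi(u,0,\dots,0),\qquad a=f',\qquad b(u)=\Phi_{p_2}(u,0,\dots,0).$$

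Let $\phi$ be real with $\phi'\in\mathcal S$. This allows decaying, step-like and periodic data. Let $v$ solve $v_t+a(v)v_x=0$ with $v(\cdot,0)=\phi$, and put $g=a\circ\phi$. We assume:

* **(H1) Nondegenerate dispersion.** $h_{p_mp_m}(u,0,\dots,0)\ne0$ for $u$ in the closure of $\phi(\Omega)$.
* **(H2) Generic catastrophe.** The function $g'$ has a negative minimum $-1/t_c$, attained at exactly one point $y_c$, and $g'''(y_c)>0$. Moreover $b(u_c)\neq0$, where $u_c=\phi(y_c)$.

Then $v$ breaks at time $t_c$ at the point $x_c=y_c+t_cg(y_c)$. Define
$$\kappa=-\frac{t_c\,g'''(y_c)}{\phi'(y_c)^3},\qquad \alpha=\Big(\frac{12\,b(u_c)}{a'(u_c)\kappa^2}\Big)^{1/7},\qquad\beta=\kappa\alpha^3,\qquad\gamma=\frac{\kappa\alpha^2}{a'(u_c)}>0,$$
$$X=\frac{x-x_c-a(u_c)(t-t_c)}{\beta\,\epsilon^{6/7}},\qquad T=\frac{t-t_c}{\gamma\,\epsilon^{4/7}}.$$

**Theorem 1.** *Assume (H1) and (H2). Fix $T_0>0$, a sufficiently large integer $s$, and a bounded real family $\phi_\epsilon$ in $\mathcal S$, for example $\phi_\epsilon=0$. For all small $\epsilon$, equation (2) with $u(\cdot,0)=\phi+\epsilon^2\phi_\epsilon$ has a unique solution*
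$$u\in\phi+C\big([0,\,t_c+\gamma T_0\epsilon^{4/7}];H^s(\Omega)\big).$$
*Uniformly for $|X|,|T|\le T_0$,*
$$u(x,t)=u_c+\alpha\,\epsilon^{2/7}\,U(X,T)+O(\epsilon^{4/7}).\tag{3}$$
*Moreover, $\sup_{t\le t_c}\|u-v\|_{L^\infty}\asymp\epsilon^{2/7}$.*

The theorem includes generalized KdV with any smooth nonlinearity, the Kawahara equation and the KdV hierarchy. It also includes Dubrovin's quasilinear family
$$h=\tfrac16u^3-\tfrac{\epsilon^2}{24}c(u)u_x^2+\epsilon^4p(u)u_{xx}^2$$
whenever the top coefficient does not vanish on the closed range of the data.

Next consider nonlocal fluxes
$$\Phi[u]=f_0(u)+P(-i\epsilon\partial_x)u+Q(-i\epsilon\partial_x)\big[f_1(u)+f_2(u)\epsilon^2u_x^2\big].\tag{4}$$
The $f_j$ are real and smooth. The symbols $P,Q$ are real, even and smooth, and all their derivatives are $O(\langle\xi\rangle^n)$ for one fixed $n$. We assume that $\xi Q$ is bounded, that $(\xi Q)'$ is the Fourier transform of a finite measure, and that either $f_2=0$ or $\xi^2Q$ is bounded. Put
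$$f=f_0+P(0)u+Q(0)f_1,\qquad b=-\tfrac12\big(P''(0)+Q''(0)f_1'\big).$$

**Theorem 2.** *Under (H2), the conclusions of Theorem 1 hold for the flux (4).*

Examples are:

* the Whitham equation, $P=\sqrt{\tanh\xi/\xi}$;
* the intermediate long wave equation, $P=\xi\coth\xi$;
* the Camassa–Holm, Degasperis–Procesi and BBM equations, $Q=(1+\xi^2)^{-1}$;
* the Volterra lattice, $Q=\sin\xi/\xi$.

**Theorem 3.** *For each $T\in\mathbb R$, the function $U(\cdot,T)$ is the only real solution of (1) in $C^4(\mathbb R)$.*

No condition at infinity is imposed in Theorem 3.

### Previous results

Formula (3) is Part 3 of the Main Conjecture of Dubrovin [D], and Theorem 3 is the uniqueness assertion of Part 2. Theorem 1 also gives, for our class of data, the existence up to $t_c$ asserted in Part 1. The profile $U$ goes back to Gurevich–Pitaevskii, Brézin–Marinari–Parisi and Suleimanov.

Claeys and Grava proved (3) for KdV [CG1] and for the KdV hierarchy [CG2]. They use inverse scattering and require analytic, negative, decaying data with a single hump. The recent account [BO, §3.3] still presents the general statement as a conjecture. For non-integrable equations there is numerical evidence [DGK], and Masoero and Raimondo [MR] justified the small-dispersion expansion for generalized KdV equations before the catastrophe. To my knowledge, (3) had not been proved for any non-integrable equation, nor for KdV with general smooth or periodic data.

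Uniqueness of $U$ was known among solutions with prescribed cube-root asymptotics, by results of Moore and Menikoff. See [Cl], where the unconditional statement is recorded as open, as it also is in [DM].

The conjecture in [D] specifies no class of solutions. Hypothesis (H1) is our condition for solving the Cauchy problem in Sobolev spaces, and it is used only in §4. We do not treat degenerate dispersion or systems.

### Method

We start from the idea of Dubrovin and Minakov [DM], who solved KdV for compactly supported perturbations of $U$. They treat the unbounded function $U$ as a background for localized perturbations. They also identify the columns of its Riemann–Hilbert problem with the Jost solutions of $\partial_X^2+2U$.

For Theorems 1 and 2 we reduce the problem to localized perturbations of $U$. As in the uniqueness lemma of [DM], the growth of such perturbations is controlled by derivatives of $U$ alone. Since $U_X=O(1/|T|)$ as $T\to-\infty$, the growth is polynomial, and an approximation accurate to all orders overcomes it. For Theorem 3 we reverse the Jost identification: the Weyl solutions of any pole-free potential determine its Stokes data.

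Viscous analogues of (3) were obtained by matched expansions by Il'in [I] and Chaturvedi–Graham [ChG]. We replace matching by symbol estimates in the style of Melrose's conormal calculus.

## 2. The background $U$

Write $\rho(X,T)=|X|^{1/3}+|T|^{1/2}$.

**Lemma 4.** *For $T\le T_0$ and $\rho$ large,*
$$|\partial_X^i\partial_T^j(U-V)|\le C_{ij}\,\rho^{-6-3i-2j}.$$
*Consequently $|\partial_X^i\partial_T^jU|\le C_{ij}(1+\rho)^{1-3i-2j}$ for all $T\le T_0$.*

*Proof.* For large $\Lambda$ put
$$w(x,t)=\Lambda^{-1}U(\Lambda^3x,\Lambda^2t)-V(x,t),\qquad\hbar=\Lambda^{-7/2},\qquad D=\hbar\partial_x.$$
We must show that $\partial_x^i\partial_t^jw=O(\hbar^2)$ at the points $(x_0,t_0)$ with $\rho=1$ and $\Lambda^2t_0\le T_0$. We work on the compact set $\{1/4\le\rho\le4,\ t\le c\}$. Here $c>0$ is so small that $V$ is smooth and $V^2/12-t>0$ on this set.

Equation (1) and KdV become
$$\tfrac1{240}D^4w+\tfrac V{12}D^2w+\big(\tfrac{V^2}2-t\big)w=-\tfrac1{24}(Dw)^2-\tfrac1{12}wD^2w-\tfrac V2w^2-\tfrac16w^3-\tfrac\hbar{12}V_xDw-\tfrac{\hbar^2}{12}V_{xx}w-\hbar^2q,\tag{5}$$
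$$w_t=-\big(Vw+\tfrac12w^2\big)_x-\tfrac{\hbar^2}{12}(V+w)_{xxx},\tag{6}$$
where $q$ is bounded with all its derivatives.

Write (5) as $DZ=\mathsf A(x,t)Z+G$, with $Z=(w,Dw,D^2w,D^3w)$. The function $G$ is polynomial in $Z$ and satisfies $G|_{Z=0}=O(\hbar^2)$ and $G_Z=O(\hbar+|Z|)$ for $|Z|\le1$. The matrix $\mathsf A$ has no imaginary eigenvalue $ik$, because
$$\tfrac{k^4}{240}-\tfrac{Vk^2}{12}+\tfrac{V^2}2-t=\tfrac1{240}(k^2-10V)^2+\tfrac{V^2}{12}-t>0 .$$

*(a) Small $w$ gives small $Z$.* Take sup norms over an $x$-interval of length $\hbar$ on which $|w|\le1$. Landau's inequality $\|Dw\|^2\le C\|w\|(\|w\|+\|D^2w\|)$ and (5) give
$$\|D^4w\|\le C(\|w\|+\|D^2w\|+\hbar^2).$$
By interpolation, $\|Z\|\le C(\|w\|+\hbar^2)$.

*(b) An interior estimate.* There are $\eta,L,C>0$ with the following property for small $\hbar$. If $DY=(\mathsf A+\mathsf B)Y+F$ and $|\mathsf B|\le\eta$ on $|x-x_1|\le nL\hbar$, then
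$$|Y(x_1)|\le2^{-n}\sup|Y|+C\sup|F|.\tag{7}$$
For $n=1$, freeze $\mathsf A$ at $x_1$. Integrate the stable component from $x_1-L\hbar$ and the unstable component from $x_1+L\hbar$. This gives (7) with $C(e^{-cL}+\eta+L\hbar)$ in place of $1/2$, and we choose $L$ large and $\eta$ small. The general case follows by iteration.

*(c) Small $Z$ gives the lemma.* Choose $\eta_1\le1$ so that $|G_Z|\le\eta$ when $|Z|\le\eta_1$ and $\hbar$ is small. Suppose that $|Z(\cdot,t_0)|\le\eta_1$ on an interval of fixed length about $x_0$. Then (7) with $n\asymp1/\hbar$ gives $Z=O(\hbar^2)$ on a smaller interval.

Assume inductively that $\partial_x^iZ=O(\hbar^2)$ for $i<k$. Then $Y=\partial_x^kZ$ is $O(\hbar)$ by the equation, and it satisfies $DY=(\mathsf A+G_Z)Y+O(\hbar^2)$. So (7) gives $Y=O(\hbar^2)$ on a smaller interval. The time derivatives are then estimated by (6).

*(d) $Z$ is small.* By (U2) there is $T_1<0$ such that $|w|\le1/\Lambda$ whenever $\Lambda^2t_0\le T_1$. In that case (a) applies.

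Otherwise $t_0=O(\Lambda^{-2})$ and $|x_0|=1+o(1)$. By (U1) and (a), $Z(\cdot,0)\to0$ uniformly on $1/2\le|x|\le2$. Equations (5) and (6) give $\hbar|Z_t|\le C(|Z|+\hbar^2)$ while $|Z|\le1$. Hence, for some $\eta_2>0$, the bound $|Z|\le\eta_2$ at one time implies $|Z|\le\eta_1$ at all times within $\hbar$ of it. Estimate (7) with a fixed $n$ then restores $|Z|\le\eta_2$ on an interval shorter by $2nL\hbar$. Repeating this, we reach $t_0$ after losing a total length $O(\hbar+\Lambda^{-2})$. So (c) applies. ∎

The next lemma solves the linearized KdV equation on the background $U$, uniformly in the starting time.

**Lemma 5.** *Let $T_1<T_0$. Let $F$ be smooth on $\mathbb R\times[T_1,T_0]$, with $|\partial_X^i\partial_T^jF|\le C_{ijN}(1+\rho)^{-N}$ for all $i,j,N$. Then*
$$L_Uw:=w_T+(Uw)_X+\tfrac1{12}w_{XXX}=F,\qquad w(\cdot,T_1)=0,$$
*has a solution satisfying bounds of the same form. Its constants depend only on $T_0$ and the $C_{ijN}$, and not on $T_1$.*

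*Proof.* By Lemma 4,
$$|U|\le C\big(\langle X\rangle^{1/3}+\langle T\rangle^{1/2}\big),\qquad|\partial_X^kU|\le C_k\langle T\rangle^{-1}\quad(k\ge1).$$
First multiply $U$ by a cutoff function of $X/R$, with $R\ge(\langle T_1\rangle+\langle T_0\rangle)^{3/2}$. These bounds persist uniformly in $R$, and the cut-off problem has a solution that is Schwartz in $X$.

After integration by parts, the $H^s$ energy identity involves only derivatives of $U$. So $\frac d{dT}\|w\|_{H^s}\le C_s\langle T\rangle^{-1}\|w\|_{H^s}+\|F\|_{H^s}$, and
$$\|w(T)\|_{H^s}\le C\int_{T_1}^T\langle T'\rangle^{C_s}\|F(T')\|_{H^s}\,dT'.\tag{8}$$
The right side is $O(\langle T\rangle^{-N})$ for every $N$.

For the weights $\mu_k=\langle X\rangle^{k/2}$ we have
$$\|[L_U,\mu_k]w\|_{H^s}\le C\langle T\rangle^{1/2}\|\mu_{k-1}w\|_{H^{s+2}}.$$
Apply (8) to $\mu_kw$ and use induction on $k$. This gives $\|\mu_kw\|_{H^s}=O(\langle T\rangle^{-N})$ for all $k,s,N$. The equation then bounds the $T$-derivatives. Finally let $R\to\infty$ along a subsequence. ∎

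## 3. An approximate solution to all orders

### Normalization

Replace $u,x,t$ by
$$\frac{u-u_c}\alpha,\qquad\frac{x-x_c-a(u_c)(t-t_c)}\beta,\qquad\frac{t-t_c}\gamma.$$
This preserves the forms (2) and (4) and the hypotheses, and we keep the same notation. The constants were chosen so that now
$$f(u)=\tfrac12u^2+f_3(u),\qquad f_3=O(u^3),\qquad b(0)=\tfrac1{12}.$$
Near the origin, $v$ satisfies
$$x=t\,a(v)-\tfrac16v^3+O(v^4),\tag{9}$$
where the remainder is a smooth function of $v$.

Put $\delta=\epsilon^{2/7}$ and $t_*=t_c/\gamma$. The time interval is $-t_*\le t\le T_0\delta^2$, and $X=x/\delta^3$, $T=t/\delta^2$. The function $U_\delta=\delta U(X,T)$ solves $u_t+uu_x+\frac{\epsilon^2}{12}u_{xxx}=0$.

Define $\Psi$ and the residual $\mathcal N$ by
$$\Phi[u]=f(u)+\tfrac{\epsilon^2}{12}u_{xx}+\Psi[u],\qquad\mathcal N(u)=u_t+\partial_x\Phi[u].$$
The linearization of $\Phi$ at a constant is a symmetric operator with constant coefficients, so it contains no odd derivatives. By Taylor's formula, $\Psi$ is therefore a finite sum of smooth functions of $p$, each multiplied by one of the monomials
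$$p_0p_2,\qquad p_j\ \ (j\ge4),\qquad p_ip_j\ \ (i,j\ge1).\tag{10}$$

### Symbol classes

Let $e(x)$ be smooth, equal to $x^4$ near $0$, positive elsewhere, and, on the line, constant for large $|x|$. Put
$$r=\big(e(x)+t^6+\delta^{12}\big)^{1/12},\qquad\text{so that }\ \delta\le r\le C.$$
For families $w$ depending on $\delta$, define two classes by the following bounds, required for all $i,j,N$ and uniformly in $\delta$:
$$M^k:\ \ |\partial_x^i\partial_t^jw|\le C\,r^{k-3i-2j},\qquad\quad S^{k,l}:\ \ |\partial_x^i\partial_t^jw|\le C\,\langle x\rangle^{-N}(\delta/r)^l\,r^{k-3i-2j}.$$
On the circle the factor $\langle x\rangle^{-N}$ is omitted.

The classes shrink as $k$ or $l$ increases, and indices add under multiplication. Smooth functions of elements of $M^0$ lie in $M^0$. The operator $\epsilon\partial_x$ maps $S^{k,l}$ to $S^{k+1/2,\,l+7/2}$.

Let $S^{k,\infty}=\bigcap_lS^{k,l}$. Then $w\in S^{k,\infty}$ exactly when $\delta^{-k}w$, as a function of $(X,T)$, satisfies the bounds of Lemma 5 uniformly in $\delta$.

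Let $u\in M^1$ with $u_x\in S^{-2,0}$, and let $w\in S^{k,l}$ with $k\ge2$, $l\ge7$. Counting indices in (10) gives
$$\Psi[u]\in S^{3,7},\qquad\Psi[u+w]-\Psi[u]\in S^{k+2,\,l+7}.\tag{11}$$
This is all that we use about $\Psi$.

### The dispersionless solution

The characteristics are $x=y+(t+t_*)g(y)$, and $v=\phi(y)$ on them. Their Jacobian is
$$J=1+(t+t_*)g'(y)=-\frac t{t_*}+\frac{t+t_*}{t_*}\,J(y,0).$$
By (H2), $J(y,0)\asymp\min(1,y^2)$. Hence, for small $c>0$, the characteristics define $v$ smoothly on
$$\mathcal R=\{-t_*-c\le t\le c\min(1,|x|^{2/3})\}\setminus\{(0,0)\}.$$
On $\mathcal R$ we have
$$d:=\min(1,\rho(x,t))\asymp\min(1,|y|)+|t|^{1/2},\qquad J\asymp d^2.$$

Say that a function has *order $k$* if $|\partial_y^i\partial_t^jw|\le C_{ij}d^{k-i-2j}$ in the coordinates $(y,t)$. The functions $\phi$ and $g$ have order $1$, and $J^{\pm1}$ has order $\pm2$. Since $\partial_x=J^{-1}\partial_y$ and $\partial_t|_x=\partial_t|_y-g\,\partial_x$, order $k$ is equivalent to
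$$|\partial_x^i\partial_t^jw|\le C_{ij}\,d^{k-3i-2j}$$
in the coordinates $(x,t)$. In particular $v$ has order $1$. On the line its derivatives decay rapidly in $x$.

For bounded $x$, the difference $v-V$ has order $2$. Indeed, by (9), as $\Lambda\to0$ the function $\Lambda^{-1}v(\Lambda^3x,\Lambda^2t)$ solves a smooth $O(\Lambda)$ perturbation of the cubic defining $V$. On $\rho\asymp1$ the real root is unique and simple, so the implicit function theorem applies.

To avoid the singularity of $v$, we use the delayed solution
$$\tilde v(x,t)=v\big(x,\,t-(T_0+1)\delta^2\big).$$
It is smooth on our whole time interval, and the correspondingly delayed $d$ is comparable to $r$.

**Lemma 6.** *If $F\in S^{0,l}$ and $l\ge7$, then the solution of $w_t+(a(\tilde v)w)_x=F$ with $w(\cdot,-t_*)=0$ belongs to $S^{2,l}$.*

*Proof.* In the characteristic coordinates of $\tilde v$, the equation is $\partial_t(Jw)=JF$. We have
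$$|\partial_y^i(JF)|\le C\langle y\rangle^{-N}\delta^l\big(\min(1,|y|)+|t'|^{1/2}\big)^{2-l-i},$$
where $t'<0$ is the delayed time. Since $l>4$, integration in time gives $|\partial_y^i(Jw)|\le C\langle y\rangle^{-N}\delta^lr^{4-l-i}$. The equation bounds the time derivatives of $Jw$. Now divide by $J$. ∎

### The first approximation

Let $\chi(x)$ be a cutoff with small support, equal to $1$ near $0$. Let $\zeta$ be a smooth function of $(X,T)$, equal to $0$ for $\rho\le\rho_1$ and to $1$ for $\rho\ge2\rho_1$. For large $\rho_1$ and small $\delta$, the support of $\zeta$ within our time interval lies in $\mathcal R$, and $d\asymp r$ there. Put
$$u^0=\zeta v+\chi\,(U_\delta-\zeta V).$$
By Lemma 4 the second term lies in $S^{1,7}$. So $u^0\in M^1$ and $u^0_x\in S^{-2,0}$.

**Lemma 7.**

1. *$u^0-\tilde v\in S^{1,2}$.*
2. *$u^0-U_\delta$ satisfies the $M^2$ bounds on $\operatorname{supp}\chi$.*
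3. *$\mathcal N(u^0)\in S^{0,7}$.*

*Proof.* Where $r\le C\delta$ the second index imposes no condition, so (1) holds there. Elsewhere, $v-\tilde v$ is the integral of $v_t$, which has order $-1$, over a time $O(\delta^2)$. This proves (1).

Away from $x=0$ we have $r\asymp1$ and $u^0-v=O(\delta^7)$ with all derivatives. With (11), this gives (2) and (3) there.

Where $\chi=1$, we have $u^0=U_\delta+z$, and $z=\zeta(v-V)$ satisfies the $M^2$ bounds. This proves (2). The terms $\epsilon^2z_{xxx}$ and $\partial_x\Psi[u^0]$ satisfy the $S^{0,7}$ bounds. Since $U_\delta$ solves KdV, the rest of $\mathcal N(u^0)$ is $\Theta(U_\delta)$, where
$$\Theta(W)=z_t+\partial_x\big[Wz+\tfrac12z^2+f_3(W+z)\big].$$
This satisfies the $M^0$ bounds, which suffices where $r\le C\delta$.

Where $\zeta=1$ we have $\Theta(V)=0$, because $v_t+f(v)_x=0$ and $V_t+VV_x=0$. Finally, $\Theta(U_\delta)-\Theta(V)$ is the $x$-derivative of the product of $U_\delta-V$ with a factor of class $M^2$. Since $U_\delta-V$ satisfies the $S^{1,7}$ bounds, (3) follows. ∎

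**Proposition 8.** *There is $\bar u\in u^0+S^{2,7}$ which has exactly the prescribed initial value and satisfies $\mathcal N(\bar u)\in S^{k,\infty}$ for every $k$.*

*Proof.* The initial value of $u^0$ differs from the prescribed one by $\delta^7$ times a bounded family in $\mathcal S$. Add this difference to $u^0$ as a time-independent function. It belongs to $S^{2,7}$. All later corrections will vanish at $t=-t_*$.

Let $u\in u^0+S^{2,7}$ and $w\in S^{k,l}$, with $k\ge2$, $l\ge7$. By (11),
$$\mathcal N(u+w)-\mathcal N(u)\in w_t+(\bar aw)_x+\tfrac{\epsilon^2}{12}w_{xxx}+S^{k-1,\,l+7},\qquad\bar a=\int_0^1a(u+\theta w)\,d\theta.\tag{12}$$
In particular this difference lies in $S^{k-2,l}$, so the residual is still in $S^{0,7}$ after the initial correction. By Lemma 7, $\bar a-a(\tilde v)\in S^{1,2}$, and $\bar a-U_\delta$ satisfies the $M^2$ bounds on $\operatorname{supp}\chi$.

*Step 1: localizing the residual.* Suppose that $\mathcal N(u)\in S^{0,l}$. Lemma 6 gives $w\in S^{2,l}$ with $w_t+(a(\tilde v)w)_x=-\mathcal N(u)$. Since $\epsilon^2w_{xxx}\in S^{0,l+7}$, formula (12) gives $\mathcal N(u+w)\in S^{0,l+2}$. Iterating produces corrections $w_n\in S^{2,7+2n}$, $n\ge0$.

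We sum them by Borel's method. Let $\vartheta\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. The functions $\vartheta(A\delta/r)$ are bounded in $M^0$ uniformly for $A\ge1$. The product $\vartheta(A\delta/r)w_n$ differs from $w_n$ by an element of $S^{2,\infty}$, and it tends to $0$ in $S^{2,6+2n}$ as $A\to\infty$. So if $A_n$ grows fast enough,
$$\sum_n\vartheta(A_n\delta/r)w_n-\sum_{n<N}w_n\in S^{2,7+2N}\qquad\text{for every }N.$$
Add the first sum to $u$. By (12), the residual now lies in $S^{0,\infty}$.

*Step 2: removing the localized residual.* Suppose that $\mathcal N(u)\in S^{k-2,\infty}$ with $k\ge2$. Use Lemma 5, with $T_1=-t_*/\delta^2$, to solve $L_U\hat w=-\delta^{2-k}\chi\,\mathcal N(u)$. Put $w=\delta^k\chi\hat w\in S^{k,\infty}$. Then
$$w_t+(U_\delta w)_x+\tfrac{\epsilon^2}{12}w_{xxx}+\mathcal N(u)$$
belongs to $S^{k-2,\infty}$ and is supported where $r\asymp1$. It therefore belongs to every $S^{k',\infty}$. By (12), $\mathcal N(u+w)\in S^{k-1,\infty}$.

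Iterate, and sum the corrections as in Step 1, now with the cutoffs $\vartheta(A_n\delta)$. ∎

For $|X|,|T|\le T_0$ we have $r\asymp\delta$, so $\bar u=U_\delta+O(\delta^2)$. This is (3) for $\bar u$. Also $\bar u-v=O(\delta)$ for $t\le0$. This bound is sharp, because $U(\cdot,0)$ is smooth and $V(\cdot,0)$ is not.

It remains to find a unique exact solution within $O(\epsilon^\infty)$ of $\bar u$. Here $O(\epsilon^\infty)$ means $O(\epsilon^N)$ for every $N$.

## 4. Stability: proof of Theorem 1

Use the stretched variables $y=(x+Kt)/\epsilon$ and $\tau=(t+t_*)/\epsilon$, with a constant $K$ chosen below. Write $\partial=\partial_y$, and let $\|\cdot\|_s$ be the $H^s$ norm in $y$. On the circle, the Sobolev constants stay bounded as the length grows. The equation becomes
$$u_\tau+\partial E(u)=0,\qquad E(u)=\Phi(u,\partial u,\dots,\partial^{2m}u)+Ku.$$

The linearization $\mathcal L_u=E'(u)$ is symmetric, with quadratic form
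$$\langle\mathcal L_uz,z\rangle=\int\Big(\sum_{i,j\le m}h_{p_ip_j}\,\partial^iz\,\partial^jz+Kz^2\Big)dy.$$
Let $\sigma=\pm1$ be the sign of $h_{p_mp_m}$ in (H1), and choose $\sigma K$ large. By interpolation,
$$\sigma\langle\mathcal L_uz,z\rangle\asymp\|z\|_m^2\tag{13}$$
whenever $(u,\partial u,\dots,\partial^mu)$ is uniformly close to $\phi(\Omega)\times\{0\}$.

Since $\bar u\in M^1$, every $(y,\tau)$-derivative of $\bar u$ of positive order is bounded by $C\epsilon r^{-2}\le C\omega$, where
$$\omega=\frac{\epsilon}{|t|+\delta^2},\qquad c\epsilon\le\omega\le\delta^{3/2},\qquad\int\omega\,d\tau\le C\log\frac1\epsilon.\tag{14}$$
Also $\bar u-\tilde v=O(\delta)$. So (13) holds at and near $\bar u$. The residual $R=\bar u_\tau+\partial E(\bar u)$ and its $\tau$-derivatives are $O(\epsilon^\infty)$ in every Sobolev norm.

**Truncation.** Let $\Pi$ be the orthogonal projection onto the frequencies $|\xi|\le n$. Solve the following ordinary differential equation in $\Pi L^2$:
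$$w_\tau+\partial\Pi G=-\Pi R,\qquad G=E(\bar u+w)-E(\bar u),\qquad w(0)=0.$$
All the estimates below are uniform in $n$. Fix $k\ge2$ and put
$$w_j=\partial_\tau^jw,\qquad s_j=m+(k-j)(2m+1),\qquad\mathcal Q=\sum_{j=0}^k\|w_j\|_{s_j}.$$
Computing the $w_j(0)$ recursively from the equation gives $\mathcal Q(0)=O(\epsilon^\infty)$. We work on the maximal time interval on which $\mathcal Q\le\epsilon$.

**Differentiated equations.** Put $\mathcal L_0=\int_0^1\mathcal L_{\bar u+\theta w}\,d\theta$, and $\mathcal L_j=\mathcal L_{\bar u+w}$ for $j\ge1$. Define $B_j$ by $\partial_\tau^jG=\mathcal L_jw_j+B_j$. Then
$$\partial_\tau w_j+\partial\Pi(\mathcal L_jw_j+B_j)=-\Pi\,\partial_\tau^jR.\tag{15}$$

We have $B_0=0$. For $j\ge1$, the chain rule shows that each term of $B_j$ is a product of:

* a smooth function of $\bar u$, $w$ and their first $2m$ space derivatives;
* a factor $\partial^lw_i$ with $l\le2m$ and $i<j$;
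* one or more further factors, each either of the same kind or a derivative of $\bar u$ of positive order.

For $i<j$ we have $s_i-2m\ge s_j+1$, and $H^{s_j+1}$ is an algebra. Therefore
$$\|B_j\|_{s_j+1}\le C(\omega+\mathcal Q)\mathcal Q\le C\omega\mathcal Q.\tag{16}$$

**Elliptic estimate.** For $z=\Pi z$ and any integer $l\ge0$,
$$\|z\|_{l+2m+1}\le C\big(\|\partial\Pi\mathcal L_{\bar u}z\|_l+\|z\|_0\big).$$
To see this, pair $\partial^{l+1}\Pi\mathcal L_{\bar u}z$ with $\partial^{l+2m+1}z$. The projection drops out, (H1) controls the leading term, and interpolation handles the rest.

For $j<k$ we also have $\|(\mathcal L_j-\mathcal L_{\bar u})w_j\|_{s_j-2m}\le C\mathcal Q^2$. So (15) and (16) give
$$\|w_j\|_{s_j}\le C\big(\|w_{j+1}\|_{s_{j+1}}+\|w_j\|_0+\omega\mathcal Q\big)+O(\epsilon^\infty).$$
Define the energy
$$\mathcal E=\sigma\sum_{j=0}^k\langle\mathcal L_jw_j,w_j\rangle\asymp\sum_{j=0}^k\|w_j\|_m^2.$$
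Since $s_k=m$ and $\omega$ is small, downward induction on $j$ yields
$$\mathcal Q\le C\mathcal E^{1/2}+O(\epsilon^\infty).\tag{17}$$

**Energy estimate.** The operator $\partial\Pi$ is skew, so $\langle\mathcal L_jw_j,\partial\Pi\mathcal L_jw_j\rangle=0$. By (15) and the symmetry of $\mathcal L_j$,
$$\frac d{d\tau}\langle\mathcal L_jw_j,w_j\rangle=\langle(\partial_\tau\mathcal L_j)w_j,w_j\rangle-2\big\langle\mathcal L_jw_j,\ \Pi(\partial B_j+\partial_\tau^jR)\big\rangle.$$
The coefficients of the quadratic form of $\partial_\tau\mathcal L_j$ are $O(\omega)$, because $s_1\ge m+1$. The last term is at most
$$C\|w_j\|_m\big(\|B_j\|_{m+1}+\|\partial_\tau^jR\|_m\big).$$
With (16) and (17) we obtain
$$\mathcal E_\tau\le C\omega\,\mathcal E+O(\epsilon^\infty).$$

By (14), the Gronwall factor is at most a fixed power of $1/\epsilon$. Hence $\mathcal E$ and $\mathcal Q$ are $O(\epsilon^\infty)$. For small $\epsilon$ this improves the assumption $\mathcal Q\le\epsilon$, so the bound holds on the whole time interval.

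**Conclusion.** Take $k$ with $s_0>s$ and let $n\to\infty$. By local compactness we obtain an exact solution $u=\bar u+w$, with $w=O(\epsilon^\infty)$ in $L^\infty H^{s_0}$ and $w_\tau\in L^\infty H^{s_1}$. By interpolation, $w$ is continuous in $H^s$.

For uniqueness, apply the $j=0$ energy identity to the difference of $u$ and another solution, with $\Pi=1$ and $R=0$. As long as the difference is small, (13) holds and Gronwall's inequality forces it to vanish. By continuity it vanishes throughout. ∎

## 5. Nonlocal equations: proof of Theorem 2

**The approximate solution.** We only need to verify (11).

Consider a multiplier all of whose derivatives are $O(\langle\xi\rangle^n)$. Write it as $(1-\epsilon^2\partial_x^2)^{n+1}$ composed with convolution, at scale $\epsilon$, by a bounded and rapidly decreasing kernel. Since $\epsilon\le\delta^3\le r^3$, the ratio $r(x+\epsilon z,t)/r(x,t)$ and its reciprocal are at most $C\langle z\rangle$. So the multiplier preserves every $S^{k,l}$.

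Write $P=P(0)+\frac12P''(0)\xi^2+\xi^4P_4$, and similarly for $Q$. Then
$$\Psi[u]=(b(u)-b(0))\epsilon^2u_{xx}-\tfrac12Q''(0)f_1''(u)\epsilon^2u_x^2+P_4(\epsilon\partial_x)^4u+Q_4(\epsilon\partial_x)^4f_1(u)+Q\big[f_2(u)\epsilon^2u_x^2\big],$$
where $P_4,Q_4,Q$ act as multipliers. Each term is such a multiplier applied to a local expression of the type (10). So (11) and Proposition 8 hold.

**Stability.** Use the variables and the truncation of §4 with $K=0$. Let $s\ge2$ and assume $\|w\|_s\le\epsilon$. We estimate each contribution to $\frac d{d\tau}\|w\|_s^2$.

* The operator $\partial P$ is skew and contributes nothing.
* The $f_0$ term contributes $O(\omega)\|w\|_s^2$, by the usual integration by parts for a scalar conservation law.
* In $H^s$ we have $f_1(\bar u+w)-f_1(\bar u)=f_1'(\bar u)w+O(\|w\|_s^2)$. The operator $\partial Q$ is bounded and skew. Its kernel, multiplied by $y$, is a finite measure. So its commutator with $f_1'(\bar u)$ has norm at most $C\|\partial\bar u\|_{L^\infty}\le C\omega$ on $L^2$. This term therefore contributes $O(\omega)\|w\|_s^2$.
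* The increment of $f_2(u)(\partial u)^2$ has $H^{s-1}$ norm at most $C\omega\|w\|_s$. When $f_2\ne0$, the operator $\partial Q$ maps $H^{s-1}$ to $H^s$. So this term also contributes $O(\omega)\|w\|_s^2$.

Thus $\frac d{d\tau}\|w\|_s^2\le C\omega\|w\|_s^2+O(\epsilon^\infty)$, and existence follows as in §4. The same estimate in $H^2$, applied to the difference of two solutions, gives uniqueness. ∎

## 6. Uniqueness of the profile: proof of Theorem 3

In this section we write $u,x,t$ for $U,X,T$. Fix $t$, and let $u$ be any real solution of (1) on $\mathbb R$. We use the Lax pair in the normalization of [DM]:
$$\mathsf U=\begin{pmatrix}0&1\\\lambda-2u&0\end{pmatrix},\qquad\mathsf W=\begin{pmatrix}A&B\\\Gamma&-A\end{pmatrix},$$
$$A=-\frac{u'\lambda}{60}-\frac{12uu'+u'''}{240},\qquad B=\frac{\lambda^2+u\lambda}{30}+\frac{6u^2+u''-60t}{120},$$
$$\Gamma=\frac{\lambda^3-u\lambda^2}{30}-\frac{60t+2u^2+u''}{120}\,\lambda+x+\frac{u^3}{15}-\frac{u'^2}{120}+\frac{uu''}{60}.$$
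Direct computation using (1) gives
$$\mathsf W_x=\mathsf U_\lambda+[\mathsf U,\mathsf W],\qquad\Delta:=A^2+B\Gamma=\frac{\lambda^5}{900}-\frac{t\lambda^3}{30}+\frac{x\lambda^2}{30}+O(\lambda).\tag{18}$$

We recall some standard Weyl theory ([CL, Chapter 9], [Ev]). If $u$ is real and continuous with $|u|\le C\langle x\rangle^{1/3}$, then $\psi''=(\lambda-2u)\psi$ is in the limit point case at $\pm\infty$. For $\operatorname{Im}\lambda>0$, its solutions in $L^2(\mathbb R_\pm)$ form a line, spanned by a solution $\psi_\pm$ with $\psi_\pm(0)=1$. This solution is analytic in $\lambda$ with values in $L^2(\mathbb R_\pm)$, and
$$\operatorname{Im}\lambda\int_x^{\pm\infty}|\psi_\pm|^2=-\operatorname{Im}\big(\psi_\pm'\overline{\psi_\pm}\big)(x).\tag{19}$$
The functions $m_\pm=\psi_\pm'(0)$ satisfy $\mp\operatorname{Im}m_\pm>0$. Moreover $m_\pm\sim\mp\sqrt\lambda$ as $\lambda\to\infty$ along each ray in the open upper half-plane. Write $\vec\psi_\pm=(\psi_\pm,\psi_\pm')^{\mathsf T}$.

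### Step 1. A Liouville theorem

*If a real solution of $u''''+10u'^2+20uu''+40u^3=0$ is bounded on $\mathbb R$ together with its first three derivatives, then $u=0$.*

Let $\mathsf W_0$ be $\mathsf W$ with the explicit $x$ and $t$ replaced by $0$. Then $\partial_x\mathsf W_0=[\mathsf U,\mathsf W_0]$. So $\mathsf W_0$ maps solutions of $\vec\psi_x=\mathsf U\vec\psi$ to solutions, and $\Delta=\lambda^5/900+O(\lambda)$ is independent of $x$. Since $\mathsf W_0$ is bounded in $x$, the linearly independent vectors $\vec\psi_\pm$ are eigenvectors of it.

Suppose that $\Delta$ has a root $\lambda_0$ with $\operatorname{Im}\lambda_0>0$. Then $\mathsf W_0(\lambda_0)$ is nilpotent and diagonalizable, hence zero for all $x$. So the real quadratic $B$ has the roots $\lambda_0$ and $\bar\lambda_0$, and $u=-2\operatorname{Re}\lambda_0$ is constant. The equation then gives $u=0$.

Otherwise all the roots of $\Delta$ are real. The sum of their squares is zero, so $\Delta=\lambda^5/900$. At $x=0$ the eigenvalues of $\mathsf W_0$ are $A+Bm_\pm$. Therefore
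$$m_--m_+=\pm\frac{\lambda^{5/2}}{15B}.$$
If $u(0)\ne0$, the right side behaves as $\lambda\to0$ like a nonzero real multiple of $\lambda^{3/2}$ or $\lambda^{5/2}$. Its imaginary part then changes sign in the upper half-plane, which is impossible. So $u(0)=0$, and by translation $u\equiv0$.

### Step 2. A growth bound

Return to a solution of (1), and put $\mu=\sum_{j=0}^3|u^{(j)}|^{1/(j+2)}$. We claim that $\mu\le C\langle x\rangle^{1/6}$. The proof is the usual rescaling argument; compare [PQS].

Suppose that $\mu(x_n)\ge n\langle x_n\rangle^{1/6}$. Let $x_n'$ maximize $\mu(x)(1-|x-x_n|)$, and put $\mu_n=\mu(x_n')$. Then $\mu_n\ge\mu(x_n)$, and $\mu\le2\mu_n$ for $|x-x_n'|\le n/(2\mu_n)$.

Along a subsequence, the functions $\mu_n^{-2}u(x_n'+y/\mu_n)$ converge locally in $C^4$. Since $x_n'\mu_n^{-6}\to0$ and $t\mu_n^{-4}\to0$, the limit satisfies the hypotheses of Step 1. But it has $\mu(0)=1$, a contradiction.

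In particular, $|u|\le C\langle x\rangle^{1/3}$, and $\mathsf W$ grows at most polynomially in $x$.

### Step 3. The Weyl solutions solve the $\lambda$-equation

Fix $\lambda$ with $\operatorname{Im}\lambda>0$, and let $I_n=\int_n^\infty|\psi_+|^2$. On $[n,n+1]$, the equation and interpolation give $\|\psi_+'\|_{L^2}\le Cn^{1/6}\|\psi_+\|_{L^2}$. Integrating (19) over this interval gives
$$I_{n+1}\le Cn^{1/6}(I_n-I_{n+1}).$$
Hence $I_n\le C\exp(-cn^{5/6})$. The same argument applies to $\psi_-$. So $\mathsf W\vec\psi_\pm\in L^2(\mathbb R_\pm)$.

By (18), $(\partial_\lambda-\mathsf W)\vec\psi_\pm$ solves $\vec\psi_x=\mathsf U\vec\psi$. Its first component lies in $L^2(\mathbb R_\pm)$. It therefore equals $c_\pm(\lambda)\vec\psi_\pm$, with $c_\pm$ analytic.

Multiply $\vec\psi_\pm$ by $\exp(-\int c_\pm\,d\lambda)$ and set $x=0$. We obtain nonzero solutions $Y_\pm$ of
$$Y_\lambda=\mathsf W(0,\lambda)\,Y\tag{20}$$
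that are proportional to $(1,m_\pm)^{\mathsf T}$ in the upper half-plane.

### Step 4. The Stokes data

Put $\theta=\lambda^{7/2}/105-t\lambda^{3/2}/3$. By (18), $\sqrt\Delta=\theta'+O(\lambda^{-3/2})$ at $x=0$. The standard theory of irregular singular points [W] gives entire solutions $y_k$ of (20), for $-3\le k\le3$, with
$$y_k=\frac{e^{\mp\theta}}{\sqrt2}\begin{pmatrix}\lambda^{-1/4}\,(1+O(\lambda^{-1/2}))\\\mp\lambda^{1/4}\,(1+O(\lambda^{-1/2}))\end{pmatrix}\tag{21}$$
in closed subsectors of $|\arg\lambda-2\pi k/7|<3\pi/7$. The upper sign is taken for even $k$. Any solution that decays along a ray in $|\arg\lambda-2\pi k/7|<\pi/7$ is a multiple of $y_k$.

On every ray in the upper half-plane, the first component of $Y_\pm$ has logarithmic derivative
$$A+Bm_\pm\sim\mp\lambda^{5/2}/30.$$
So $Y_+$ decays along $\arg\lambda=\pi/14$ and $4\pi/7$, while $Y_-$ decays along $\arg\lambda=2\pi/7$ and $6\pi/7$. Thus $y_0$ is proportional to $y_2$, and $y_1$ is proportional to $y_3$.

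Comparing (21) in the overlapping sectors shows that both constants of proportionality equal $1$. Complex conjugation exchanges $y_k$ and $y_{-k}$. Hence only three distinct solutions remain:
$$e_r=y_0=y_{\pm2},\qquad e_u=y_1=y_3,\qquad e_d=y_{-1}=y_{-3}.$$

Their determinants are constant in $\lambda$. On the positive axis, (21) gives $\det(e_u,e_r)=\det(e_d,e_r)=-1$. On the negative axis it gives $\det(e_u,e_d)=-i$. Therefore
$$e_r=ie_u-ie_d.\tag{22}$$
This is the relation satisfied by the Jost solutions of $U$ in [DM]. We have now derived it for every real pole-free solution.

### Step 5. Conclusion

Let $u$ and $\tilde u$ be two real solutions of (1) on $\mathbb R$ with the same $t$. The matrix
$$N=(\tilde e_u,\tilde e_d)(e_u,e_d)^{-1}$$
is entire, and by (22) it also maps $e_r$ to $\tilde e_r$.

Apply (21) to $(e_u,e_r)$ on $0\le\arg\lambda\le6\pi/7$, to $(e_d,e_r)$ on the conjugate sector, and to $(e_u,e_d)$ on the remaining sector. In every direction this gives
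$$N=\begin{pmatrix}1+O(\lambda^{-1/2})&O(\lambda^{-1})\\O(1)&1+O(\lambda^{-1/2})\end{pmatrix}.$$
By Liouville's theorem, $N=\begin{pmatrix}1&0\\c&1\end{pmatrix}$ with $c$ constant.

Thus $\tilde{\mathsf W}=N\mathsf WN^{-1}$ at $x=0$, so $\tilde B=B$ and $\tilde A=A-cB$. Comparing degrees in $\lambda$ gives $c=0$. The polynomials $A$ and $B$ determine $u,u',u'',u'''$ at $x=0$. Hence $u=\tilde u$, and (U1) completes the proof. ∎

## References

[BO] *An explicit formula for the solution of the Benjamin–Ono equation and its applications*, arXiv:2610.00770.

[ChG] S. Chaturvedi, C. Graham, *The inviscid limit of viscous Burgers at nondegenerate shock formation*, arXiv:2204.01170.

[Cl] T. Claeys, *Asymptotics for a special solution to the second member of the Painlevé I hierarchy*, J. Phys. A 43 (2010), 434012.

[CG1] T. Claeys, T. Grava, *Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann–Hilbert approach*, Comm. Math. Phys. 286 (2009), 979–1009.

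[CG2] T. Claeys, T. Grava, *The KdV hierarchy: universality and a Painlevé transcendent*, arXiv:1101.2602.

[CV] T. Claeys, M. Vanlessen, *The existence of a real pole-free solution of the fourth order analogue of the Painlevé I equation*, Nonlinearity 20 (2007), 1163–1184.

[CL] E. Coddington, N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, 1955.

[D] B. Dubrovin, *On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour*, Comm. Math. Phys. 267 (2006), 117–139.

[DGK] B. Dubrovin, T. Grava, C. Klein, *Numerical study of breakup in generalized Korteweg–de Vries and Kawahara equations*, arXiv:1101.0268.

[DM] B. Dubrovin, A. Minakov, *On a class of compact perturbations of the special pole-free joint solution of KdV and $P_I^2$*, arXiv:1901.07470.

[Ev] W. N. Everitt, *On a property of the m-coefficient of a second-order linear differential equation*, J. London Math. Soc. (2) 4 (1972), 443–457.

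[I] A. M. Il'in, *Matching of Asymptotic Expansions of Solutions of Boundary Value Problems*, AMS, 1992.

[MR] D. Masoero, A. Raimondo, *Semiclassical limit for generalized KdV equations before the gradient catastrophe*, arXiv:1107.0461.

[PQS] P. Poláčik, P. Quittner, Ph. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007), 555–579.

[W] W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.
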